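\documentclass{amsart}
\usepackage{amssymb}

\newcommand\x{\mathcal X}
\newcommand\xlm{\x_{\ell,m}}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\BB{\mathcal B}
\newcommand\SOL{\mathcal S}
\newcommand\nn{\mathbf n}
\newcommand\sol{\mathbf s}
\newcommand\artanh{\operatorname{artanh}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title[Lambert Series and Random Walks]{Lambert Series and Random Walks on Regular Hyperbolic Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine the Green function and the spectral radius of the simple random walk on the $1$-skeleton of every regular tessellation of the hyperbolic plane. Both are expressed by two series of Lambert type in the roots of an explicit infinite system of equations. The system is found by counting paths according to their winding around a cell, a vertex and an edge.

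Its truncations give algebraic numbers that converge doubly exponentially fast to the spectral radius. For the surface group of genus $2$ the spectral radius is $0.662812284370\dots$, and the truncation of size four is within $10^{-441}$ of it.
\end{abstract}
\maketitle

\section{Introduction}
Let $\xlm$ be the graph formed by the vertices and edges of the tessellation of the hyperbolic plane by regular $m$-gons, $\ell$ of which meet at each vertex. Throughout, $\ell,m\ge3$ and $(\ell-2)(m-2)>4$. We write $\mu_{\ell,m}$ for the spectral radius of the simple random walk on $\xlm$. The graph $\x_{4g,4g}$ is the standard Cayley graph of the surface group of genus $g$, and the case most studied is $\mu_2=\mu_{8,8}$.

Laurent Bartholdi and Tullio Ceccherini-Silberstein~\cite{BC} proved $\mu_2\ge0.6623$ by enumerating a family of loops, and Bartholdi~\cite{Ba} reached $0.6624$ with a larger family. Upper bounds were given in~\cite{BCCH} and~\cite{Zu}. The best published estimates we know are
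\[0.662772\le\mu_2\le0.662816,\]
due respectively to S\'ebastien Gou\"ezel~\cite{Go} and Tatiana Nagnibeda~\cite{Na}; see~\cite{HN} for other tessellations. A non-rigorous extrapolation in~\cite{Go} suggested $\mu_2=0.662812\dots$.

We replace these estimates by an exact description of $\mu_{\ell,m}$, valid for all $\ell$ and $m$. For real numbers $1<u_1^{-1}<z_1<u_2^{-1}<z_2<\cdots$ tending to infinity, put
\begin{equation}\label{eq:def}
\begin{gathered}
\Phi(z)=\prod_k\left(\frac{1+u_kz}{1+u_k/z}\right)^{(-1)^{k-1}},\\
\Gamma_j=\sum_k\frac{(-1)^{k-1}u_k^j}{1-u_k^2}\quad(j=1,2),\qquad
\Lambda=\frac{1+\ell\,\Gamma_2}{\Gamma_1},
\end{gathered}
\end{equation}
and consider the equations
\begin{equation}\label{eq:S}
\Phi(z_k)=(-1)^k\Phi(-z_k)=z_k^{\theta_k},\qquad
\theta_k=\begin{cases}1-2/m&\text{for $k$ odd,}\\ 2/\ell&\text{for $k$ even.}\end{cases}
\end{equation}
They have exactly one solution for each small $u_1$, and these solutions continue as a non-singular analytic curve. We show in Theorem~\ref{thm:exact} that $(\Lambda,\Gamma_1)$ parametrizes the Green function of $\xlm$, and that
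\[\ell\,\mu_{\ell,m}=\text{the first critical value of $\Lambda$ along this curve.}\]

Keeping only $u_1,\dots,u_N$ and $z_1,\dots,z_{N-1}$ yields in the same way, for $N$ large, an algebraic number $\mu^{(N)}$. By Theorem~\ref{thm:alg},
\[|\mu_{\ell,m}-\mu^{(N)}|\le e^{-c\varkappa^N},\qquad\text{where }\varkappa>1,\quad\varkappa+\varkappa^{-1}=\sqrt{(\ell-2)(m-2)},\]
for some $c>0$. In genus $2$ we make the constants explicit (Theorem~\ref{thm:two}). The error is less than $10^{-75}$ for $N=3$ and less than $10^{-441}$ for $N=4$, and already $N=2$ gives
\[0.662812284370<\mu_2<0.662812284371.\]

The idea of diagonalizing the rotation around a point is that of Rodney Baxter's corner transfer matrices~\cite{Bx}. Their truncations were reduced to small closed systems for the square-lattice Ising model in~\cite{Ts}, and were used numerically on hyperbolic lattices in~\cite{UKGN}. Winding numbers have been treated through twisted Laplacians by Richard Kenyon~\cite{Ke}, and on the square lattice through elliptic functions by Timothy Budd~\cite{Bu}. We also borrow the method of reflection positivity~\cite{FILS}. Our starting point is that the three centres of rotation of $\xlm$ impose enough relations on one another to close the system.

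Section~\ref{sec:prelim} collects the results we quote and some identities for $\Phi$. In Section~\ref{sec:wind} we derive~\eqref{eq:S} from the random walk, and in Section~\ref{sec:curve} we prove that its solutions form a non-singular curve. Section~\ref{sec:radius} contains the three theorems.

\section{Preliminaries}\label{sec:prelim}
The letters $c$ and $C$ denote positive constants that may change from line to line.

\subsection{Random walks}
Let $A$ be the adjacency operator of $\x=\xlm$, and let $\rho=\|A\|=\ell\mu_{\ell,m}$. For $\lambda>\rho$, give a path of length $n$ the \emph{weight} $\lambda^{-n-1}$. The total weight of the paths from $x$ to $y$ is $(\lambda-A)^{-1}(x,y)$. We denote it by $G(\lambda)$ if $x=y$, and by $G_1(\lambda)$ if $x$ and $y$ are neighbours, so that
\begin{equation}\label{eq:res}
\lambda G(\lambda)=1+\ell\,G_1(\lambda).
\end{equation}

Gou\"ezel and Steven Lalley~\cite{GL} proved that, for a symmetric, irreducible, finitely supported random walk on a cocompact Fuchsian group, the series $g(r)=\sum p^{(n)}(1,1)r^n$ is finite at its radius of convergence $r_0$, and $g(r_0)-g(r)\sim C\sqrt{r_0-r}$ as $r\uparrow r_0$. Take the group of orientation-preserving symmetries of $\x$, with the uniform measure on the elements that move a given vertex to a neighbour. For $n\ge1$ its return probabilities are those of $\x$ divided by $\ell$. Hence
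\begin{equation}\label{eq:GL}
G(\rho)<\infty,\qquad G(\rho)-G(\lambda)\sim C\sqrt{\lambda-\rho}\quad(\lambda\downarrow\rho).
\end{equation}

\subsection{Fomin's identity}
Let $W(x,y)$ be the total weight, assumed finite, of the paths from $x$ to $y$ in a graph. Sergey Fomin~\cite[Theorem~6.1]{Fo} showed that $\det(W(x_i,y_j))$ is the sum, over all permutations $\sigma$, of $\operatorname{sgn}\sigma$ times the weight of the families of paths $\gamma_i$ from $x_i$ to $y_{\sigma(i)}$ in which $\gamma_j$ avoids the loop-erasure of $\gamma_i$ whenever $i<j$. In particular the determinant is positive if disjoint paths exist for the identity and for no other permutation.

\subsection{Pick functions}
By a \emph{Pick function} we mean a meromorphic function $f$ on $\C$ that is real on $\R$ and maps the upper half-plane to itself. Its zeros and poles are real, simple and alternate, and $f'>0$ between poles. If $0<f(0)<\infty$, the Nevanlinna representation of $\log f$ reads
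\begin{equation}\label{eq:exp}
f(\zeta)=f(0)\exp\int_{\{x\in\R:\,f(x)<0\}}\left(\frac1{x-\zeta}-\frac1x\right)dx.
\end{equation}

\subsection{Configurations}
\begin{defn}
Let $2\le N\le\infty$. A \emph{configuration of size $N$} is a sequence $0<a_1<b_1<a_2<b_2<\cdots$ that ends with $a_N$ if $N$ is finite, and tends to infinity otherwise. We set $u_k=e^{-a_k}$ and $z_k=e^{b_k}$, and define $\Phi,\Gamma_1,\Gamma_2,\Lambda$ by~\eqref{eq:def}. The configuration is a \emph{solution} if~\eqref{eq:S} holds for $1\le k<N$.
\end{defn}
The product and series converge because they alternate, and $\Phi$ is meromorphic on $\C^*$. Let $E$ be the set of real $s$ with $|s|\in[a_1,a_2]\cup[a_3,a_4]\cup\cdots$, where $a_{N+1}=\infty$. The function $h(\tau)=\log\Phi(e^\tau)$ is odd and holomorphic for $|\Im\tau|<\pi$, and
\begin{equation}\label{eq:h}
h'(\tau)=\int_E\frac{ds}{2+2\cosh(\tau-s)}=1-\int_{\R\setminus E}\frac{ds}{2+2\cosh(\tau-s)}.
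\end{equation}
On the strip $\Sigma=\{|\Im\tau|\le\pi/2\}$ the integrand has positive real part. We read off
\begin{equation}\label{eq:hb}
0<\Re h'<1\text{ and }|h'|\le\pi/2\text{ on }\Sigma,\qquad|h''|\le h'\text{ on }\R.
\end{equation}
Put $H(z)=z\Phi'(z)/\Phi(z)$. Letting $\tau\to b_k+i\pi$ in~\eqref{eq:h} gives $H(-z_k)<0$ for $k$ even and $H(-z_k)>1$ for $k$ odd. Together with a direct computation at $\pm1$, this yields
\begin{equation}\label{eq:H}
(-1)^{k-1}\bigl(H(-z_k)-\theta_k\bigr)>0,\qquad H(\pm1)=2(\pm\Gamma_1-\Gamma_2).
\end{equation}
Finally write $z=e^\tau$ and $\zeta=\sinh\tau$, and define $R$ by
\begin{equation}\label{eq:R}
\frac{1+R}{1-R}=\frac{\Phi(z)}{\Phi(-z)}=\prod_k\left(\frac{\sinh a_k+\zeta}{\sinh a_k-\zeta}\right)^{(-1)^{k-1}}.
\end{equation}
The product has the form~\eqref{eq:exp}, with the integral taken over $\sinh E$. So $R$ is an odd Pick function of $\zeta$. For a solution, its poles in $\Sigma$ are the points $\tau=\pm b_k$ with $k$ odd, and its zeros are $0$ and the $\pm b_k$ with $k$ even.

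\section{Winding Computations}\label{sec:wind}
In this section $\lambda>\rho$ is fixed.

\subsection{Paths around a cell, a vertex and an edge}
Consider a point $o$, a subgraph $\mathcal Y$ of $\x$ and an integer $p$ of one of three kinds:
\begin{itemize}
\item[(c)] $o$ is the centre of a cell, $\mathcal Y=\x$ and $p=m$;
\item[(v)] $o$ is a vertex, $\mathcal Y$ is $\x$ without that vertex, and $p=\ell$;
\item[(e)] $o$ is the midpoint of an edge, $\mathcal Y$ is $\x$ without that edge, and $p=2$.
\end{itemize}
Exactly $p$ vertices of $\mathcal Y$ are closest to $o$. Lift $\mathcal Y$ to the universal cover of the plane punctured at $o$, on which the polar angle $\phi$ is a real number. The lifts of the closest vertices form a sequence $(x_n)_{n\in\Z}$, and we may assume $\phi(x_n)=2\pi n/p$. Let $\omega_n$ be the total weight of the paths from $x_0$ to $x_n$ in the lifted graph. Projecting paths shows that $\sum\omega_n<\infty$. We add a superscript c, v or e when the kind matters.

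\begin{lem}\label{lem:mom}
There is a finite positive measure $\nu$ on $[0,1)$ such that $\omega_n=\int s^{|n|}\,d\nu(s)$ for all $n$. It is atomic, and its atoms can accumulate only at $0$. In case \textup{(c)} there are infinitely many atoms.
\end{lem}
\begin{proof}
Closed paths at a vertex project injectively to closed paths. So the adjacency operator $\tilde A$ of the lifted graph has norm at most $\rho$, and $Q=\lambda-\tilde A$ is positive and invertible.

Let $\varsigma$ be the reflection in one of the rays $\phi=0$ and $\phi=-\pi/p$. It is an automorphism of the lifted graph. By planarity, an edge that joins the two open sides of the ray has the form $\{x,\varsigma x\}$. Let $f$ be a real, finitely supported function on $\{x_n:n\ge0\}$, with even and odd parts $f_\pm$. Put $F_-=Q^{-1}f_-$, and let $F_+$ be the even function obtained by changing the sign of $F_-$ on the negative side. Then $(f_+,F_+)=(f_-,F_-)$. Also $(F_+,QF_+)\le(F_-,QF_-)$, since only the terms of the edges $\{x,\varsigma x\}$ change. Therefore
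\[(f_+,Q^{-1}f_+)\ge2(f_+,F_+)-(F_+,QF_+)\ge(f_-,Q^{-1}f_-),\]
that is, $(\varsigma f,Q^{-1}f)\ge0$. So the matrices $(\omega_{i+j})_{i,j\ge0}$ and $(\omega_{i+j+1})_{i,j\ge0}$ are positive semidefinite. As $\omega_n=\omega_{-n}\to0$, Stieltjes' moment theorem provides $\nu$. On the unit circle,
\begin{equation}\label{eq:Om}
\Omega(y):=\sum_{n\in\Z}\omega_ny^n=\int\frac{(1-s^2)\,d\nu(s)}{1+s^2-s(y+1/y)}.
\end{equation}

Let $A_t$ be the adjacency operator of $\mathcal Y$ in which a step that sweeps the angle $\phi$ around $o$ has coefficient $e^{t\phi}$. These angles tend to $0$ at infinity, so $A_t-A_0$ is an entire family of compact operators. By the analytic Fredholm theorem~\cite[Theorem~VI.14]{RS}, $(\lambda-A_t)^{-1}$ is meromorphic in $t\in\C$. For imaginary $t$, $\Omega(e^{2\pi t/p})$ is a sum of $p$ of its entries. Hence the integral in~\eqref{eq:Om} extends meromorphically to $\C^*$, and Stieltjes inversion in the variable $y+1/y$ gives the second assertion.

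In case (c), choose inductively closed paths $C_1,\dots,C_n$ in $\x$ that wind once around $o$, and paths $\gamma_i$ from the projection of $x_0$ to the root of $C_i$, so that $C_i$ avoids $C_j$ and $\gamma_j$ for $j<i$. The path $\gamma_iC_i^{2iM}\gamma_i^{-1}$ lifts to a path from $x_{-imM}$ to $x_{imM}$. This lift stays in $|\phi|\le2\pi iM+O(1)$, and its parts over $\gamma_i$ lie in $|\phi|\ge2\pi iM-O(1)$. So the $n$ lifts are disjoint for large $M$. The vertices $x_j$ lie in order on the boundary of one face, so no other pairing of the initial with the terminal vertices is realized by disjoint paths. By Fomin's identity $\det(\omega_{(i+j)mM})_{1\le i,j\le n}>0$, and $\nu$ has at least $n$ atoms.
\end{proof}

\subsection{The equations}
\begin{prop}\label{prop:sol}
For each $\lambda>\rho$ there is an infinite solution $\sol(\lambda)$ with $\Gamma_1=G(\lambda)$, $\Gamma_2=G_1(\lambda)$ and $\Lambda=\lambda$.
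\end{prop}
\begin{proof}
Fix an edge $e=\{v,v'\}$ with midpoint $o$, and let $|z|=1$. For a path with both ends in $\{v,v'\}$, multiply its weight by $z^{\phi/\pi}$, where $\phi$ is the angle it sweeps around $o$. The paths that avoid $e$ give a $2\times2$ matrix of total weights, with eigenvectors $(1,\pm1)$ and eigenvalues $\Omega^{\mathrm e}(\pm z)$. Put $K(z)=1/\Omega^{\mathrm e}(-z)$, and define $\alpha,\beta$ by $\alpha\pm\beta=K(\pm z)$.

Now allow $e$, and declare that the steps $v\to v'$ and $v'\to v$ sweep the angles $\varepsilon\pi$ and $\varepsilon'\pi$, where $\varepsilon,\varepsilon'=\pm1$. Cutting paths at their uses of $e$ shows that the matrix of total weights becomes
\begin{equation}\label{eq:W}
W_{\varepsilon\varepsilon'}=\begin{pmatrix}\alpha&-\beta-z^{\varepsilon}\\-\beta-z^{\varepsilon'}&\alpha\end{pmatrix}^{-1}.
\end{equation}
Write $W=W_{+-}$ and $\Psi(z)=(K(z)+z)/(K(z)+1/z)$. All these functions are meromorphic on $\C^*$, and~\eqref{eq:W} gives
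\begin{gather}
\Psi(z)=\frac{W(v,v)+W(v,v')}{W(v,v)+W(v',v)},\qquad
\Psi(z)\Psi(-z)=\frac{W_{--}(v,v)}{W_{++}(v,v)},\label{eq:Psi}\\
R_\lambda:=\frac{\Psi(z)-\Psi(-z)}{\Psi(z)+\Psi(-z)}=(z-1/z)\,W(v,v).\label{eq:Rl}
\end{gather}

\emph{The configuration.} The choice $(+,-)$ amounts to bending $e$ so that $o$ lies in the cell to the left of $v\to v'$. Hence
\begin{equation}\label{eq:cell}
\begin{gathered}
W(v,v)=\sum_j\omega^{\mathrm c}_{mj}z^{2j},\\
W(v,v')=\sum_j\omega^{\mathrm c}_{mj+1}z^{2j+1},\qquad
W(v',v)=\sum_j\omega^{\mathrm c}_{mj-1}z^{2j-1}.
\end{gathered}
\end{equation}
With $\zeta=(z-1/z)/2$ it follows that
\begin{equation}\label{eq:Rint}
R_\lambda=\int\frac{2(1-s^{2m})\,\zeta}{(1-s^m)^2-4s^m\zeta^2}\,d\nu^{\mathrm c}(s).
\end{equation}
By Lemma~\ref{lem:mom} this is an odd Pick function of $\zeta$ with infinitely many poles. Let $\sinh b_1<\sinh b_2<\cdots$ be its positive poles and zeros, the poles having odd indices. With $b_0=0$, let $a_k\in(b_{k-1},b_k)$ be the point where $R_\lambda(\sinh a_k)=(-1)^{k-1}$. This defines the configuration $\sol(\lambda)$.

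We claim that its function $\Phi$ is $\Psi$. Apply~\eqref{eq:exp} to $(1+R_\lambda)/(1-R_\lambda)$ and compare with~\eqref{eq:R}. We get $R=R_\lambda$, so $\Psi/\Phi$ is even. For $\Re z\ge0$ we have $\Re K>0$ by~\eqref{eq:Om}. Thus $\Psi$ is holomorphic and non-zero there, with bounded argument, and so is $\Phi$ by~\eqref{eq:hb}. Hence $\Psi/\Phi=z^{2n}e^{f(z)}$ with $n\in\Z$ and $f$ holomorphic on $\C^*$ with bounded imaginary part. By Liouville's theorem $f$ is constant. For $z\ge1$ both $\Psi$ and $\Phi$ lie between $1$ and $Cz$, and they agree at $1$. This proves the claim.

\emph{Odd $k$.} Here $R$ has a pole at $z=z_k$, so $\Phi(-z)=-\Phi(z)$, and $z=s^{-m/2}$ for an atom $s$ of $\nu^{\mathrm c}$. The residues at $z$ of the three functions~\eqref{eq:cell} are in the ratio $1:sz:(sz)^{-1}$. By~\eqref{eq:Psi}, $\Phi(z)=sz=z^{1-2/m}$.

\emph{Even $k$.} Cut closed paths at their returns to $v$, and slide $o$ along $e$ towards $v$. The other edges leave $v$ at angles $2\pi i/\ell$ from $e$, with $0<i<\ell$. The edge $e$ counts as $i=\ell$ when it is bent to the clockwise side of $o$, and as $i=0$ otherwise. With $I_+=\{1,\dots,\ell\}$ and $I_-=\{0,\dots,\ell-1\}$ we obtain
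\[\frac1{W_{\varepsilon\varepsilon'}(v,v)}=\lambda-\sum_{i\in I_\varepsilon}\ \sum_{j\in I_{-\varepsilon'}}\ \sum_{n\in\Z}\omega^{\mathrm v}_{n\ell+j-i}\,z^{2n}.\]
At $z=z_k$ the function $R$ vanishes. So $\Phi(-z)=\Phi(z)>0$, and $1/W(v,v)$ has a pole, whence $z=s^{-\ell/2}$ for an atom $s$ of $\nu^{\mathrm v}$. The residue of the innermost sum is proportional to $s^{j-i}$. Thus the residues of $1/W_{++}(v,v)$ and $1/W_{--}(v,v)$ are in the ratio $s^{-1}:s$. By~\eqref{eq:Psi}, $\Phi(z)^2=s^{-2}$, that is, $\Phi(z)=z^{2/\ell}$.

\emph{The Green function.} At $z=1$ the eigenvalues of~\eqref{eq:W} are $G\mp G_1=1/(K(\pm1)\pm1)$. Differentiating $\Psi$ gives $H(\pm1)=\pm2/(K(\pm1)\pm1)$. By~\eqref{eq:H} we get $\Gamma_1=G$ and $\Gamma_2=G_1$, and then $\Lambda=\lambda$ by~\eqref{eq:res}.
\end{proof}

\section{The Curve of Solutions}\label{sec:curve}
We now study~\eqref{eq:S} without reference to the graph.

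\subsection{A recursion}
Let $p_k=m$ for $k$ odd and $p_k=\ell$ for $k$ even, and let $\delta=1-2/\ell-2/m>0$. Given a configuration, put $d_0=0$ and $d_k=a_k-d_{k-1}$, and set
\[n_k=2b_k-p_kd_k,\qquad n_k'=a_k+a_{k+1}-2b_k\qquad(k<N),\]
with $n_k=n_k'=0$ for $k\ge N$. The configuration is recovered from $a=a_1$ and $\nn=(n_k,n_k')_{k\ge1}$ by
\begin{equation}\label{eq:rec}
\begin{gathered}
d_1=a,\qquad d_{k+1}=(p_k-2)d_k-d_{k-1}+n_k+n_k',\\
a_k=d_k+d_{k-1},\qquad b_k=(p_kd_k+n_k)/2.
\end{gathered}
\end{equation}
We use~\eqref{eq:rec} to define $a_k$ and $b_k$ at every point $(a,\nn)$ of the complex Banach space $\BB=\C\times\ell^1$. The \emph{gaps of index $k$} are the three numbers
\begin{gather*}
a_{k+1}-a_k=d_{k+1}-d_{k-1},\\
2(b_k-a_k)=d_{k+1}-d_{k-1}-n_k',\qquad2(a_{k+1}-b_k)=d_{k+1}-d_{k-1}+n_k'.
\end{gather*}

Put $a_{1-j}=-a_j$ for $j\ge1$. Let $q_{kj}=e^{a_j-b_k}$ for $j\le k$, and $q_{kj}=e^{b_k-a_j}$ for $j>k$. In the next sums $j$ is restricted to $1-N\le j\le N$. We have
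\begin{equation}\label{eq:log}
\log|\Phi(\pm z_k)|=|E\cap[0,b_k]|+\sum_j(-1)^{j-1}\log(1\pm q_{kj}),
\end{equation}
and the length $|E\cap[0,b_k]|$ is $d_k$ for $k$ even and $b_k-d_k$ for $k$ odd. Adding and subtracting the two equations, we see that~\eqref{eq:S} is equivalent to
\begin{equation}\label{eq:T}
\begin{aligned}
n_k&=-\frac{p_k}2\sum_j(-1)^{k-j}\log(1-q_{kj}^2),\\
n_k'&=\log\sum_{j>k}(-1)^{k+1-j}\frac{\artanh q_{kj}}{q_{k,k+1}}-\log\sum_{j\le k}(-1)^{k-j}\frac{\artanh q_{kj}}{q_{kk}}.
\end{aligned}
\end{equation}
We write this as $\nn=T_N(a,\nn)$, where the components of $T_N$ of index $k\ge N$ are zero.

\begin{lem}\label{lem:apriori}
Every solution satisfies
\begin{equation}\label{eq:apriori}
b_{k+1}-b_k\ge2\delta,\qquad b_k\le\tfrac12p_k(a_k+\log2).
\end{equation}
Its sequence $\nn$ is summable. Uniformly over all solutions of all sizes, the tails $\sum_{j\ge k}(|n_j|+|n_j'|)$ tend to $0$ as $k\to\infty$, and $\|\nn\|\to0$ as $a_1\to\infty$.
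\end{lem}
\begin{proof}
By~\eqref{eq:hb} the function $h(\tau)/\tau=\int_0^1h'(t\tau)\,dt$ is $\frac12$-Lipschitz on $\R$. It equals $\theta_k$ at $b_k$, which gives the first inequality. The sum in~\eqref{eq:log} with the plus sign is a difference of two alternating sums, each in $[0,\log2]$. So $|2b_k/p_k-d_k|\le\log2$. This gives the second inequality, and also $b_k-a_k\ge\delta b_k-\log4$.

Let $i=\max(k-1,1)$, and suppose that $\epsilon=4e^{-\delta a_i}$ is small. Then $q_{kk}$, $q_{k,k-1}/q_{kk}$ and (when it occurs) $q_{k,k+2}/q_{k,k+1}$ are at most $\epsilon$. Since $|\Phi(z_k)|=|\Phi(-z_k)|$, the alternating sums of the $\artanh q_{kj}$ over $j\le k$ and over $j>k$ have the same modulus. Hence $q_{k,k+1}=O(\epsilon)$, and~\eqref{eq:T} gives $|n_k|+|n_k'|=O(\epsilon)$. The remaining assertions follow from $a_i\ge a_1+2\delta(i-2)$.
\end{proof}

Recall that $\varkappa>1$ is defined by $\varkappa+\varkappa^{-1}=\sqrt{(\ell-2)(m-2)}$.

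\begin{lem}\label{lem:T}
\textup{(1)} Every infinite solution has a neighbourhood in $\BB$ on which $a_k,b_k=O(\varkappa^k)$ and the gaps of index $k$ have real part at least $c\varkappa^k$. There $T_\infty$ is holomorphic with compact derivative. For large $N$, the maps $T$, $\Gamma_1$ and $\Lambda$ of size $N$ are holomorphic there too, and differ from those of infinite size by $O(e^{-c\varkappa^N})$.

\textup{(2)} There is $a^\circ$ such that, for all $N\le\infty$ and $a\ge a^\circ$, exactly one solution of size $N$ has $a_1=a$. It depends analytically on $a$, and $d\Lambda/da>0$.
\end{lem}
\begin{proof}
The numbers $D_k=\sqrt{p_k-2}\,d_k$ satisfy
\[D_{k+1}-(\varkappa+\varkappa^{-1})D_k+D_{k-1}=\sqrt{p_{k+1}-2}\,(n_k+n_k').\]
Hence $D_k=L\varkappa^k+O(|a|+\|\nn\|)$ for a bounded linear form $L$ on $\BB$. At an infinite solution $L>0$, because $a_k\to\infty$. This gives the bounds on $a_k$, $b_k$ and the gaps. The components of $T_\infty$ of index $k$ are then uniformly $O(e^{-c\varkappa^k})$. By Cauchy's estimate so are their derivatives, whence compactness. The terms omitted in size $N$ add up to $O(e^{-c\varkappa^N})$. This proves (1).

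If $\nn=0$, then $D_k$ is a fixed positive multiple of $a(\varkappa^k-\varkappa^{-k})$. So for $\Re a$ large and $\|\nn\|\le1$ the gaps of index $k$ have real part at least $c\varkappa^k\Re a$. There, uniformly in $N$,
\[\|T_N\|=O(e^{-c\Re a}),\qquad\Lambda=e^a\bigl(1+O(e^{-c\Re a})\bigr).\]
By Cauchy's estimate $T_N(a,\cdot)$ is a contraction of the ball $\|\nn\|\le\frac12$. Its fixed point is holomorphic in $a$ and is a solution for real $a$, and Cauchy's estimate also gives $d\Lambda/da>0$. By Lemma~\ref{lem:apriori} every solution with $a_1$ large lies in this ball.
\end{proof}

\subsection{The direction of the crossings}
At $b_k$ the graph of $h$ meets the line of slope $\theta_k$ through the origin. The direction in which it crosses is recorded by
\[\sigma_k=(-1)^{k-1}\bigl(h'(b_k)-\theta_k\bigr).\]

\begin{lem}\label{lem:cross}
For every infinite solution there is $k_0\ge1$ such that $\sigma_k\le0$ for $k<k_0$ and $\sigma_k>0$ for $k\ge k_0$.
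\end{lem}
\begin{proof}
The gaps tend to infinity, so $\sigma_k>0$ for large $k$ by~\eqref{eq:h}. It therefore suffices to find a non-decreasing function on $(0,\infty)$ whose value at each $b_k$ has the sign of $\sigma_k$.

Put $\vartheta(\tau)=\pi h(\tau)/(2\tau)$. By~\eqref{eq:hb}, $0<\Re\vartheta<\pi/2$ on $\Sigma$, so $\cos\vartheta$ and $\sin\vartheta$ have positive real part. Define
\[Y=\frac1R\log\frac{\cos\vartheta}{\cos(\pi/\ell)}-R\log\frac{\sin\vartheta}{\cos(\pi/m)},\qquad Z=Y\sinh\tau.\]
We have $\vartheta(b_k)=\pi/\ell$ for $k$ even and $\vartheta(b_k)=\pi/2-\pi/m$ for $k$ odd. So the logarithms cancel the poles at $\pm b_k$, and $Z$ is even and holomorphic on $\Sigma$. As $R$ is a Pick function of $\zeta$, the value $Z(b_k)$ has the sign of $(-1)^{k-1}\vartheta'(b_k)$, which is that of $\sigma_k$. We shall prove that $\Im Z\ge0$ on the half-strip $\Re\tau\ge0$, $0\le\Im\tau\le\pi/2$. Since $Z$ is real on the real axis, this implies $Z'\ge0$ on $(0,\infty)$.

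The function $Z$ is real on both axes. On the upper side write $\tau=\frac\pi2(t+i)$ with $t>0$, and $\vartheta=x+iy$. Then $h=(xt-y)+i\beta$ with $\beta=x+yt$. By~\eqref{eq:hb},
\begin{equation}\label{eq:range}
0<\beta<\pi/2,\qquad0<xt-y<\pi t/2.
\end{equation}
Here $\Phi(-z)=\overline{\Phi(z)}$, so $R=i\tan\beta$. Also $\Im Z=\cosh(\pi t/2)\Re Y$, and
\[\Re Y=\tan\beta\,\arctan(\cot x\tanh y)-\cot\beta\,\arctan(\tan x\tanh y).\]
This expression and~\eqref{eq:range} are invariant under $(x,y,\beta)\mapsto(\frac\pi2-x,-y,\frac\pi2-\beta)$, so we may assume $y\ge0$. Let $r=\cot x\tanh y\le y/x$. From $t>y/x$ we get $\beta\ge(1+r^2)x$, hence $\tan\beta\ge(1+r^2)\tan x$. As $\arctan r\ge r/(1+r^2)$, the first term of $\Re Y$ is at least $\tanh y$. As $\beta\ge x$, the subtracted term is at most $\tanh y$. So $\Im Z\ge0$ on the upper side.

It remains to control $Z$ on the segments $\Re\tau=a_k$ as $k\to\infty$. There $|\zeta|/\sinh a_k\to1$, and the factors of~\eqref{eq:R} other than the $k$th have product $\pm1+o(1)$. Hence $|R|\to1$ uniformly. Both $h(\tau)$ and $\tau-h(\tau)$ increase on $\R$, and $a_k/b_{k-1}$ is bounded, so $h(a_k)/a_k$ stays in a compact subset of $(0,1)$. Since $h'$ is bounded on $\Sigma$, the logarithms in $Y$ stay bounded. Thus $Z=O(e^{a_k})$ on these segments. For $\epsilon>0$, the harmonic function
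\[\Im Z+\epsilon\Re e^{3(\tau-i\pi/4)/2}\]
is therefore non-negative on the boundaries of rectangles that exhaust the half-strip. We conclude by the maximum principle, letting $\epsilon\to0$.
\end{proof}

\subsection{Tangent vectors}
\begin{prop}\label{prop:curve}
At every infinite solution the derivative of $\nn-T_\infty(a,\nn)$ is surjective, with a kernel of dimension one. So the infinite solutions form a real-analytic manifold $\SOL$ of dimension one. The map $(\Gamma_1,\Gamma_2):\SOL\to\R^2$ is an immersion.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:T} the derivative is a Fredholm operator of index $1$. Take a real vector in its kernel, and denote by a dot the derivative along it. It suffices to show that the vector is zero in each of the two cases
\[\dot b_{k_0}=0\qquad\text{and}\qquad\dot\Gamma_1=\dot\Gamma_2=0,\]
where $k_0$ is given by Lemma~\ref{lem:cross}. Indeed the first case bounds the dimension of the kernel by one.

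We have $\dot a_k=O(\varkappa^k)$. Put $w_k=\cosh b_k$ and
\[\xi(w)=\sum_{k\ge1}\frac{(-1)^k\dot a_k}{w+\cosh a_k}.\]
For fixed $\tau$, the derivative of $\log\Phi(\pm e^\tau)$ along our vector is $\pm\sinh\tau\,\xi(\pm\cosh\tau)$. So the linearization of~\eqref{eq:S} is
\begin{equation}\label{eq:lin}
\pm\sinh b_k\;\xi(\pm w_k)+\bigl(H(\pm z_k)-\theta_k\bigr)\dot b_k=0.
\end{equation}
In the first case $\xi$ vanishes at $\pm w_*$ with $w_*=w_{k_0}$. In the second it vanishes at $\pm w_*$ with $w_*=1$, by~\eqref{eq:H} and $\dot H(\pm1)=\pm\xi(\pm1)$. In both cases
\[\Xi(w)=\frac{\xi(w)}{w^2-w_*^2}\prod_{j\ge1}\left(1+\frac w{\cosh a_j}\right)\]
is entire. Suppose that it is not identically zero.

Write $\Xi(w)\Xi(-w)=F(w^2)$. The product over $j$ has sign $(-1)^k$ at $-w_k$. By~\eqref{eq:lin} and~\eqref{eq:H}, $F(w_k^2)$ is therefore a non-negative multiple of $(-1)^{k-1}\sigma_k$ for $k\ne k_0$. Also $F(0)\ge0$. By Lemma~\ref{lem:cross}, $F$ weakly alternates in sign along the sequence $0,w_1^2,w_2^2,\dots$ with $w_{k_0}^2$ removed. Hence, for every $n$, the function $\Xi$ has at least $n-1$ zeros in $|w|\le w_n$, counted with multiplicity. Jensen's formula gives
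\[\max_{|w|=w_n}\log|\Xi(w)|\ge\sum_{k=1}^n(b_n-b_k)-b_n-O(n).\]
On the other hand, for large $n$ we have $|w+\cosh a_k|\ge\frac12\max(w_n,\cosh a_k)$ on this circle. So $\xi=O(\varkappa^n/w_n)$ there, and
\[\max_{|w|=w_n}\log|\Xi(w)|\le\sum_{k=1}^n(b_n-a_k)-3b_n+O(n).\]
Together these give $2b_n\le\sum_{k\le n}(b_k-a_k)+O(n)\le b_n+O(n)$, which contradicts $b_n\ge c\varkappa^n$.

Thus $\xi=0$, and all $\dot a_k$ vanish. By~\eqref{eq:lin} and~\eqref{eq:H}, so do all $\dot b_k$.
\end{proof}

\section{The Spectral Radius of Simple Random Walks}\label{sec:radius}
The \emph{principal branch} of size $N$ is the connected component of the set of solutions of size $N$ that contains those of Lemma~\ref{lem:T}(2). We always follow it from the end $a_1=\infty$.

\subsection{The exact value}
\begin{lem}\label{lem:cont}
The map $\sol$ of Proposition~\ref{prop:sol} extends to a continuous map $[\rho,\infty)\to\SOL$, and $a_1\to\infty$ as $\lambda\to\infty$.
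\end{lem}
\begin{proof}
By~\eqref{eq:Rint}, $R_\lambda/\zeta$ is a Pick function of $\zeta^2$. So~\eqref{eq:exp} gives
\[R_\lambda=2G(\lambda)\,\zeta\prod_k\left(1-\frac{\zeta^2}{\sinh^2b_k}\right)^{(-1)^k}.\]
Let $\lambda>\rho$ tend to some $\lambda_0\ge\rho$. Since $G(\rho)<\infty$, formulas~\eqref{eq:Rl} and~\eqref{eq:cell} show that $R_\lambda$ converges on the segment $\zeta\in[-i,i]$. The limit $R$ is asymptotic to $2G(\lambda_0)\zeta$ at $0$.

Pass to a sequence along which every $b_k$ converges in $[0,\infty]$. The spacing in~\eqref{eq:apriori} allows passage to the limit in the product. If $b_1\to0$, then $R=0$, which is false. If $b_n$ were the first to tend to infinity, $R$ would be given by the product over $k<n$. This rational function crosses the value $(-1)^{n-1}$ beyond its last zero or pole. Then $a_n$ would stay bounded, contradicting~\eqref{eq:apriori}.

So the $b_k$ converge to the values of $\tau$ at the poles and zeros of $R$, and the $a_k$ to the intermediate values where $R=\pm1$. The limit is a solution that depends only on $\lambda_0$. By Lemma~\ref{lem:apriori} the convergence takes place in $\BB$.

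Finally, \eqref{eq:hb} and~\eqref{eq:H} give $\theta_1=h(b_1)/b_1\le e^{b_1}h'(0)\le2e^{b_1}G(\lambda)$. So $b_1\to\infty$ with $\lambda$, and then $a_1\to\infty$ by~\eqref{eq:apriori}.
\end{proof}

\begin{thm}\label{thm:exact}
Let $\ell,m\ge3$ and $(\ell-2)(m-2)>4$. The principal branch of infinite size is a non-singular analytic curve. Along it $\Lambda$ decreases from $+\infty$ to a first critical point, which is a non-degenerate local minimum. Up to and including that point, the Green function of $\xlm$ satisfies $G(\Lambda)=\Gamma_1$. At that point,
\[\mu_{\ell,m}=\frac{\dfrac1\ell+\displaystyle\sum_{k\ge1}\frac{(-1)^{k-1}u_k^2}{1-u_k^2}}{\displaystyle\sum_{k\ge1}\frac{(-1)^{k-1}u_k}{1-u_k^2}}.\]
\end{thm}
\begin{proof}
The map $\sol$ is continuous, and it is injective because $\Lambda(\sol(\lambda))=\lambda$. By Proposition~\ref{prop:curve} and Lemmas~\ref{lem:T}(2) and~\ref{lem:cont}, it parametrizes an initial arc of the principal branch, ending at $\sol(\rho)$. On this arc $\Gamma_1=G(\Lambda)$.

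As $\ell\,\Gamma_2=\Lambda\Gamma_1-1$, Proposition~\ref{prop:curve} shows that $d\Gamma_1$ and $d\Lambda$ never vanish together on $\SOL$. For $\lambda>\rho$ we have $-\infty<G'(\lambda)<0$, so neither vanishes at $\sol(\lambda)$. At $\sol(\rho)$, \eqref{eq:GL} forces $d\Lambda=0$. So $\Gamma_1$ is a local coordinate there, and $\Lambda-\rho\sim C^{-2}(\Gamma_1-G(\rho))^2$. The critical value is $\rho=\ell\mu_{\ell,m}$.
\end{proof}

\subsection{Algebraic approximations}
Let $N$ be finite. Suppose that the principal branch of size $N$ is non-singular up to and including a first critical point of $\Lambda$, and that this point is a local minimum. We then denote the critical value by $\ell\mu^{(N)}$.

The number $\mu^{(N)}$ is algebraic. Indeed, in the variables $u_k$ and $z_k$, the set of solutions and the function $\Lambda$ are semialgebraic over $\mathbb Q$. The local minimum values of $\Lambda$ form a finite set, and by the Tarski--Seidenberg theorem this set is semialgebraic over $\mathbb Q$.

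\begin{thm}\label{thm:alg}
Let $\ell,m\ge3$ and $(\ell-2)(m-2)>4$. There is $c>0$ such that, for all large $N$, the algebraic number $\mu^{(N)}$ is defined and $|\mu_{\ell,m}-\mu^{(N)}|\le e^{-c\varkappa^N}$.
\end{thm}
\begin{proof}
Take a compact arc $\mathcal A\subset\SOL$ that runs from a point $\sol(\lambda)$ with $a_1>a^\circ$ to slightly beyond $\sol(\rho)$. By Proposition~\ref{prop:curve} and the previous proof, the map $(\nn-T_\infty,\Gamma_1)$ has an invertible derivative along $\mathcal A$. Apply the implicit function theorem and Lemma~\ref{lem:T}(1). For large $N$, and for $\gamma$ in a fixed complex neighbourhood of $\Gamma_1(\mathcal A)$, the equations $\nn=T_N(a,\nn)$ and $\Gamma_1=\gamma$ of size $N$ have a locally unique, non-degenerate root. It is holomorphic in $\gamma$, real for real $\gamma$, and within $O(e^{-c\varkappa^N})$ of the root for $N=\infty$.

These solutions prolong the arc of Lemma~\ref{lem:T}(2), on which $\Lambda$ has no critical point. By Cauchy's estimate, $\Lambda$ and its first two derivatives in $\gamma$ differ by $O(e^{-c\varkappa^N})$ from those for $N=\infty$. The only critical point on $\mathcal A$ is a non-degenerate minimum, and the theorem follows.
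\end{proof}

\subsection{The surface group of genus two}
Let $\ell=m=8$. Then $\varkappa=3+2\sqrt2$, and the numbers $\gamma_k=\varkappa^k+\varkappa^{-k}$, for $k\ge0$, are $2,6,34,198,1154,\dots$.

\begin{thm}\label{thm:two}
For $\ell=m=8$ the number $\mu^{(N)}$ is defined for every $N\ge2$, and
\[|\mu_2-\mu^{(N)}|\le\tfrac12e^{-0.88\gamma_N}.\]
Moreover
\[0.662812284370<\mu_2<0.662812284371.\]
\end{thm}
\begin{proof}
\emph{A contraction.} Let $a$ lie in $U=\{\Re a\ge0.9,\ |\Im a|\le0.05\}$. Let $\nn^0$ be the sequence whose only non-zero entry is $n_1'=-\log(1-e^{-2a})$; this entry has positive real part. Let $B_r$ be the closed ball of radius $r$ around $\nn^0$. By~\eqref{eq:rec},
\[a_{k+1}-a_k=\gamma_ka+\sum_{j<k}\gamma_{k-j}(n_j+n_j')+n_k+n_k'.\]
Each gap of index $k$ is thus $\gamma_ka$ plus a combination of the entries of $\nn$ with coefficients in $[0,\gamma_{k-1}]$. On $B_r$ its real part is at least $0.9\gamma_k-r\gamma_{k-1}$. For $r=0.2$ these bounds are $5$, $29.4$, $171.4,\dots$.

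So on $B_{0.2}$ the numbers $q_{11}^2$, $q_{12}^2$ and $e^{a_1-a_2}$ have modulus at most $e^{-5}$, while $|e^{-2a}|\le e^{-1.8}$. Insert this in~\eqref{eq:T}. For every $N$, the components $n_1$, $n_1'$ and $n_2'$ of $T_N-\nn^0$ have modulus at most $0.055$, $0.0065$ and $0.008$, and the others add up to less than $10^{-9}$. Hence $T_N(a,\cdot)$ maps $B_{0.2}$ into $B_{0.07}$. By Cauchy's estimate it contracts $B_{0.07}$ with ratio at most $0.07/0.13<0.54$. Its fixed point $\nn_N(a)$ is holomorphic in $a$, and for real $a$ it describes a non-singular initial arc of the principal branch. Let $\Lambda_N(a)$ be the corresponding value of $\Lambda$.

\emph{The truncation error.} Let $N$ be finite and $\epsilon_N=e^{-0.88\gamma_N}$. On $B_{0.07}$ we have $|e^{a_N-a_{N+1}}|\le\epsilon_N$. Let $\nn^*$ be $\nn_\infty(a)$ with its entries of index $k\ge N$ replaced by $0$. This does not change $a_1,b_1,\dots,a_N$.

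Consider the terms of the sums in~\eqref{eq:T}, for $k<N$, that are omitted in size $N$. The largest has $k=N-1$ and $j=N+1$, and modulus at most $1.01\epsilon_N$. The others add up to less than $0.1\epsilon_N$, and the sums under the logarithms lie within $0.2$ of $1$. Therefore $\|\nn^*-T_N(a,\nn^*)\|\le2\epsilon_N$, and $\|\nn^*-\nn_N(a)\|\le5\epsilon_N$.

On $B_{0.2}$ we have $|u_2/u_1|\le e^{-5}$, so in every size $\Lambda/(e^a+7e^{-a})$ is within $0.01$ of $1$. This quotient is then $0.08$-Lipschitz on $B_{0.07}$. Omitting the $u_k$ with $k>N$ changes it there by at most $0.02\epsilon_N$. Altogether,
\begin{equation}\label{eq:err}
|\Lambda_N(a)-\Lambda_\infty(a)|\le\tfrac12\epsilon_N\,|e^a+7e^{-a}|\qquad(a\in U).
\end{equation}

\emph{Size two.} Put $z_1=s^{-4}$. The equations $\Phi(\pm z_1)=\pm sz_1$ are equivalent to
\[\frac{u_1\pm u_2}{1+u_1u_2}=\frac{s\pm s^7}{1\pm s^8},\]
and they give
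\begin{equation}\label{eq:L2}
\Lambda_2=8\,\frac{s+s^7}{1+s^8}+\frac{(1-s^2)(1-s^8)(1-s^{14})}{s(1-s^6)(1+s^8)^2}=\sum_{j\ge0}c_js^{2j-1}.
\end{equation}
Here $c_0,\dots,c_4$ are $1,7,0,1,4$. The series $(1-s^2)/(1-s^6)$ has coefficients $0$ and $\pm1$, and $(1-s^8)/(1+s^8)^2=\sum_i(2i+1)(-s^8)^i$. So $|c_j|\le8+2(j/4+1)^2\le j^2$ for $j\ge5$. Put $x=-\log s$. Since $\sum_{j\ge5}(2j-1)^2j^2(0.16)^j<\frac12$, we get
\[\partial_x^2\Lambda_2\ge\tfrac12e^x\ge1.25\qquad\text{for }s\le0.4.\]
Evaluating the rational function~\eqref{eq:L2} and its derivative at $s_0=0.3737967$ gives
\begin{equation}\label{eq:num}
\Lambda_2=5.30249827496750\dots,\qquad|\partial_x\Lambda_2|<3\cdot10^{-7}.
\end{equation}

\emph{Conclusion.} Let $a\ge0.95$ be real. We have $x=a+n_1/8$, where $n_1$ is the first entry of $\nn_2(a)$. Cauchy's estimate on discs of radius $0.05$ gives $|x-a|<0.01$, $|dx/da-1|<0.2$ and $|d^2x/da^2|\le7$. So $x$ is a coordinate on $[0.95,\infty)$. On this range $s\le0.4$, and $x_0=-\log s_0=0.984\dots$ is an interior point.

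By~\eqref{eq:err} and Cauchy's estimate, the first two derivatives of $\Lambda_N-\Lambda_2$ in $x$ have modulus at most $10^{-9}e^x$, for every $N\le\infty$. Hence $\partial_x^2\Lambda_N\ge1$, and $\Lambda_N$ has a single critical point on this range. It is its minimum, and lies within $10^{-6}$ of $x_0$. The minimum value is $8\mu^{(N)}$ for finite $N$, and it is $8\mu_2$ for $N=\infty$ by Theorem~\ref{thm:exact}. As $e^a+7e^{-a}<8$ near $x_0$, the first assertion follows from~\eqref{eq:err}.

By~\eqref{eq:num} and $\partial_x^2\Lambda_2\ge1$,
\[0.66281228437093<\mu^{(2)}<0.66281228437094.\]
Since $\frac12\epsilon_2<5.1\cdot10^{-14}$, the second assertion follows.
\end{proof}

\begin{remark}
In the Euclidean case $\ell=m=4$, the system~\eqref{eq:S} is solved by $u_k=q^{2k-1}$ and $z_k=q^{-2k}$, because the sums in~\eqref{eq:log} then cancel in pairs. The series $4\Gamma_1$ and $1+4\Gamma_2$ become Jacobi's Lambert series for $\vartheta_2^2(q^2)$ and $\vartheta_3^2(q^2)$. The identity $G(\Lambda)=\Gamma_1$ is then the classical expression of the Green function of the square lattice by an elliptic integral. In the hyperbolic case the exponents $a_k$ grow geometrically instead of linearly.
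\end{remark}

\begin{remark}
Theorem~\ref{thm:exact} describes $\mu_{\ell,m}$ through an infinite system, and it does not decide whether $\mu_2$ is algebraic. We have not determined the sign of $\mu_{\ell,m}-\mu^{(N)}$, nor whether the first minimum of $\Lambda$ is its minimum over all infinite solutions.
\end{remark}

\end{document}
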